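\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}

\title{On the non-triviality of real forms of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct algebras over $\bR$ which become polynomial rings over $\bC$ but are not polynomial rings over $\bR$. More precisely, over any formally real field and for any $n\geqslant 6$, there are infinitely many pairwise non-isomorphic separable $\A^n$-forms. We also determine the possible homology groups of a simply connected real locus of a real form of an affine space.
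\end{abstract}

\section{Introduction}

All rings below, apart from rings of matrices, are commutative and unital. We write $R^{[n]}$ for a polynomial ring in $n$ variables over a ring $R$, and $i$ for $\sqrt{-1}$. An algebra $A$ over a field $k$ is a {\it separable $\A^n$-form} if $A\otimes_k L=L^{[n]}$ for some finite separable extension $L$ of $k$. It is {\it trivial} if $A=k^{[n]}$. When $k=\bR$ we speak of a {\it real form}.

For a finitely generated algebra $A$ over a subfield of $\bR$, the {\it real locus} $M(A)$ is the set of $\bR$-valued points of $A$ with the Euclidean topology. By $P(m,d)$ we denote the Moore space obtained by attaching a $(d+1)$-cell to the $d$-sphere along a map of degree $m$. Its only possibly non-zero reduced homology group is $H_d=\bZ/m\bZ$, and $\pi_1P(m,1)=\bZ/m\bZ$.

It is classical that separable $\A^1$-forms are trivial. The case of the plane is due to T. Kambayashi (\cite[Theorem 3]{K}):

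\medskip
\noindent
{\bf Theorem A.} Every separable $\A^2$-form over a field is trivial.

\medskip
This was extended to principal ideal domains by A. K. Dutta in characteristic zero (\cite{D}), and by P. Ghosh and N. Gupta in general (\cite{GG}):

\medskip
\noindent
{\bf Theorem B.} Let $R$ be a PID containing a field $k$, and let $A$ be an $R$-algebra. If $A\otimes_kL=(R\otimes_kL)^{[2]}$ for a separable extension $L$ of $k$, then $A=R^{[2]}$.

\medskip
Theorem A leaves the following question, known for $k=\bR$ as the Complexification Problem (see \cite{Kr} and the survey \cite{G}).

\medskip
\noindent
{\bf Question 1.} Let $n\geqslant 3$. Is every separable $\A^n$-form over a field trivial?

\medskip
For $n=3$ and characteristic zero, there are affirmative answers when the form carries a suitable group action or locally nilpotent derivation (\cite{DK}, \cite{KR}, \cite{DGL}). Certain other smooth rational affine varieties have infinitely many real forms (\cite{DFM}). The recent counterexample to the Cancellation Problem in \cite{O} is a stably polynomial $\bC$-algebra, and does not concern descent of the ground field. To our knowledge, no non-trivial separable $\A^n$-form was known for any $n$.

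We answer Question 1 in the negative with the following examples (Theorem \ref{main}):

\medskip
\noindent
{\bf Theorem C.} For every odd $m\geqslant 1$ there is an explicit $\bQ$-algebra $A_m$ such that $A_m\otimes_{\bQ}\bQ(i)=\bQ(i)^{[6]}$ and $M(A_m)$ is homotopy equivalent to $P(m,1)$.

\medskip
As a consequence we obtain (Theorem \ref{fields}):

\medskip
\noindent
{\bf Theorem D.} Let $k$ be a formally real field, for instance $\bQ$ or $\bR$, and let $n\geqslant 6$. Then there are infinitely many separable $\A^n$-forms over $k$, all split by $k(i)$, which are pairwise non-isomorphic and remain so after adjoining variables. They can be chosen so that none is a retract of a polynomial ring over $k$.

\medskip
The cases $n=3,4,5$, and fields which are not formally real, are not settled here.

By Smith theory, the real locus of a real form of $\A^n$ has the mod $2$ homology of a point. In view of Theorem C, one can ask:

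\medskip
\noindent
{\bf Question 2.} Is there any further restriction on the homology of the real locus?

\medskip
For simply connected real loci there is none (Theorem \ref{homology}):

\medskip
\noindent
{\bf Theorem E.} Let $G_2,\ldots,G_r$ be abelian groups. There is a real form $A$ of some affine space with $M(A)$ simply connected, $H_d(M(A),\bZ)\cong G_d$ for $2\leqslant d\leqslant r$, and $H_d(M(A),\bZ)=0$ for $d>r$, if and only if every $G_d$ is finite of odd order.

\medskip
This is an algebraic counterpart of L. Jones' converse to Smith's theorem (\cite{J}).

Our starting point is the proof of \cite[Theorem 2.5]{GG}, which builds on the reduction of A. Sathaye (\cite{S}). There one enlarges a polynomial subring by dividing the equations of a centre by a prime element. The new ring is again polynomial when a change of variables makes the centre linear. Ghosh and Gupta test this condition after extending the base, and in two variables the outcome descends. We perform one step of the same kind, with a quadric as the prime element, and with a centre which can be made linear over $\bQ(i)$ but not over $\bR$.

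Several other ingredients have earlier sources. The step above is an affine modification, and the topology of such modifications was studied by S. Kaliman and M. Zaidenberg (\cite{KZ}). T. Asanuma combined them with real topology to construct non-linearizable torus actions (\cite{A}). Our centre is the graph of a power map of a quadric, of the kind used for spheres by R. Wood (\cite{W}). Its choice was suggested by F. Morel's $\A^1$-degree (\cite{M}), whose rank and signature record the complex and the real degree of a map. None of these results is needed in the proofs.

\section{Main Theorems}

We begin with two classical results. The first is due to P. A. Smith (see \cite[Chapter III]{Br}).

\begin{thm}\label{smith}
The fixed point set of a smooth involution of $\bR^N$ has the mod $2$ homology of a point.
\end{thm}

The second is a form of the Artin--Lang homomorphism theorem (see \cite[Theorem 4.1.2]{BCR}).

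\begin{thm}\label{al}
A finitely generated $\bQ$-subalgebra of a formally real field admits a ring homomorphism to $\bR$.
\end{thm}

Let $I$ be an ideal of a domain $S$ and $0\neq u\in I$. We write $S[I/u]$ for the subring of $S[1/u]$ generated over $S$ by the elements $h/u$ with $h\in I$. It suffices to let $h$ run through generators of $I$. Inverting $u$ in $S[I/u]$ gives back $S[1/u]$.

The next lemma is the reduction step, carried out after a base change.

\begin{lem}\label{step}
Let $L$ be a field extension of $k$, let $I$ be an ideal of a polynomial ring $S$ over $k$, and let $0\neq u\in I$. Suppose that there are variables $y_1,\ldots,y_a,z_1,\ldots,z_b$ of $S\otimes_kL$ over $L$ such that
$$
u\in L[y_1,\ldots,y_a]\quad\text{and}\quad I\otimes_kL=(u,z_1,\ldots,z_b).
$$
Then $S[I/u]\otimes_kL=L[y_1,\ldots,y_a,z_1/u,\ldots,z_b/u]=L^{[a+b]}$.
\end{lem}

\begin{proof}
As $L$ is flat over $k$, the ring $S[I/u]\otimes_kL$ is the subring of $(S\otimes_kL)[1/u]$ generated over $S\otimes_kL$ by the $z_j/u$. The generators $z_j=u\cdot(z_j/u)$ are redundant, because $u\in L[y_1,\ldots,y_a]$. The remaining $a+b$ generators are algebraically independent, since the ring has transcendence degree $a+b$ over $L$.
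\end{proof}

Real loci will be computed with the following standard fact.

\begin{lem}\label{collar}
Let $u$ be a smooth function on a manifold $M$ with $du\neq0$ on $M_0:=\{u=0\}$. Put $M_+:=\{u\geqslant0\}$ and $M_-:=\{u\leqslant 0\}$. Then the inclusions $M_\pm\setminus M_0\subseteq M_\pm$ are homotopy equivalences, and $M$ is homotopy equivalent to the double mapping cylinder of $M_-\leftarrow M_0\rightarrow M_+$.
\end{lem}

\begin{proof}
Both $M_+$ and $M_-$ are manifolds with boundary $M_0$, and the boundary of a manifold has a collar.
\end{proof}

We now define the algebras $A_m$. For triples $a,b$ with entries in a $\bQ$-algebra, put
$$
\langle a,b\rangle:=a_1b_1+a_2b_2-a_3b_3,\qquad q(a):=\langle a,a\rangle .
$$
We identify the triple $a$ with the matrix
$$
\begin{pmatrix} a_1& a_2+a_3\\ a_2-a_3&-a_1\end{pmatrix}.
$$
Every $2\times2$ matrix of trace zero arises in this way. The determinant of this matrix is $-q(a)$, and its square is the scalar $q(a)$.

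Let $S:=\bQ[x_1,x_2,x_3,t_1,t_2,t_3]=\bQ^{[6]}$. Let $X$ and $T$ be the matrices of the triples $x$ and $t$, and let $D:=\operatorname{diag}(1,-1)$. For odd $m\geqslant1$ put
$$
F_m:=(TD)^mD .
$$
Then
\begin{equation}\label{rec}
F_1=T\quad\text{and}\quad F_{m+2}=(TD)\,F_m\,(DT).
\end{equation}
Since $(DT)(TD)=q(t)$ is a scalar, induction shows that $F_m$ has trace zero. Let $f=(f_1,f_2,f_3)$ be the triple corresponding to $F_m$. Taking determinants gives
\begin{equation}\label{norm}
q(f)=q(t)^m .
\end{equation}
For example, if $m=3$ and $\delta:=t_2^2-t_3^2$, then
$$
f=\bigl(t_1(t_1^2-3\delta),\ t_2(3t_1^2-\delta),\ t_3(3t_1^2-\delta)\bigr).
$$
Set
$$
u:=q(x)-1,\qquad I_m:=\bigl(q(t)-1,\ x_1-f_1,\ x_2-f_2,\ x_3-f_3\bigr)\subseteq S .
$$
By \eqref{norm}, $u\in I_m$. We define
$$
A_m:=S[I_m/u]=S[w_0,w_1,w_2,w_3],
$$
where
$$
w_0:=\frac{q(t)-1}{u},\qquad w_j:=\frac{x_j-f_j}{u}\quad(j=1,2,3).
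$$

The following lemma will straighten the centre $I_m$ over $\bQ(i)$. Its proof uses a familiar device: conjugates of elementary matrices lift along surjections of rings.

\begin{lem}\label{lift}
Let $L:=\bQ(i)$. For every odd $m\geqslant 1$ there is a matrix $E_m\in SL_2(L[t_1,t_2,t_3])$ such that
$$
E_mTE_m^{-1}\equiv F_m \pmod{q(t)-1}.
$$
\end{lem}

\begin{proof}
The matrix $iD$ has determinant one, and
$$
iD=\begin{pmatrix}1&i-1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&-i-1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-i&1\end{pmatrix}.
$$
Write this product as $(1+N_1)\cdots(1+N_4)$, so that each $N_j$ has trace and determinant zero. Put
$$
G:=(1+TN_1T)(1+TN_2T)(1+TN_3T)(1+TN_4T).
$$
The matrix $TN_jT$ has determinant zero, and its trace is $q(t)\operatorname{tr}N_j=0$. Hence $\det(1+TN_jT)=1$, and $G\in SL_2(L[t_1,t_2,t_3])$.

All congruences below are modulo $q(t)-1$. We have $T^2\equiv1$, so $1+TN_jT\equiv T(1+N_j)T$ and $G\equiv i\,TDT$. By \eqref{rec},
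$$
GTG^{-1}\equiv (TDT)\,T\,(TDT)\equiv TDTDT=F_3
$$
and
$$
(G\cdot iD)\,F_m\,(G\cdot iD)^{-1}\equiv (TD)^2F_m(DT)^2=F_{m+4}.
$$
Thus we may take $E_1:=1$, $E_3:=G$ and $E_{m+4}:=G\cdot iD\cdot E_m$.
\end{proof}

We can now establish Theorem C.

\begin{thm}\label{main}
Let $m\geqslant1$ be odd and $L:=\bQ(i)$. Then
\begin{enumerate}
\item[\rm(i)] $A_m\otimes_{\bQ}L=L^{[6]}$;
\item[\rm(ii)] $M(A_m)$ is homotopy equivalent to $P(m,1)$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $E:=E_m$ be as in Lemma \ref{lift}, and let $x'$ be the triple corresponding to $X':=E^{-1}XE$. The passage from $x$ to $x'$ is an invertible linear substitution over $L[t_1,t_2,t_3]$. Therefore $S\otimes_{\bQ}L=L[x',t]$. As $\det X'=\det X$, we also have $u=q(x')-1$.

Modulo $q(t)-1$ we have $X-F_m\equiv E(X'-T)E^{-1}$. Hence
\begin{align*}
I_m\otimes_{\bQ}L&=\bigl(q(t)-1,\ t_1-x_1',\ t_2-x_2',\ t_3-x_3'\bigr)\\
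&=\bigl(u,\ t_1-x_1',\ t_2-x_2',\ t_3-x_3'\bigr).
\end{align*}
Lemma \ref{step}, with $y_j=x_j'$ and $z_j=t_j-x_j'$, gives
\begin{equation}\label{split}
A_m\otimes_{\bQ}L=L\left[x_1',x_2',x_3',\frac{t_1-x_1'}{u},\frac{t_2-x_2'}{u},\frac{t_3-x_3'}{u}\right]=L^{[6]}.
\end{equation}

(ii) By \eqref{split}, $A_m$ is smooth of dimension six, and $A_m/uA_m$ is smooth of dimension five. So $M:=M(A_m)$ is a manifold and Lemma \ref{collar} applies to $u$. We describe the three pieces in turn.

\smallskip
\noindent
{\it Step} 1: {\it The piece $M_0$.}
Write $w=(w_1,w_2,w_3)$. Since $x=f+uw$, equation \eqref{norm} gives
$$
u=q(t)^m-1+2u\langle f,w\rangle+u^2q(w).
$$
Dividing by $u$, we get
$$
1=w_0\bigl(1+q(t)+\cdots+q(t)^{m-1}\bigr)+2\langle f,w\rangle+u\,q(w).
$$
Modulo $uA_m$ we therefore have
$$
q(t)\equiv1,\qquad x\equiv f,\qquad mw_0\equiv 1-2\langle f,w\rangle .
$$
Let $C:=\bQ[t_1,t_2,t_3]/(q(t)-1)$. These congruences show that the homomorphism $C^{[3]}\to A_m/uA_m$ sending the variables to $w_1,w_2,w_3$ is well defined and surjective. Its source is an affine domain of dimension five, and its target has dimension five. Hence it is an isomorphism.

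Thus $t$ and $w$ identify $M_0$ with $H\times\bR^3$, where $H$ is the hyperboloid $t_1^2+t_2^2-t_3^2=1$. On $M_0$ we have $x=f(t)$. The space $M_0$ deformation retracts onto the circle
$$
\Gamma:=\{\,t=(\cos\theta,\sin\theta,0),\ w=0\,\}.
$$
On $\Gamma$ the matrix $TD$ is the rotation through the angle $\theta$. Since $F_m=(TD)^mD$, it follows that
\begin{equation}\label{wind}
x=(\cos m\theta,\ \sin m\theta,\ 0)\quad\text{on }\Gamma .
\end{equation}

\smallskip
\noindent
{\it Step} 2: {\it The piece $M_-$.}
As $A_m[1/u]=S[1/u]$, the functions $x$ and $t$ identify $M_-\setminus M_0$ with $\{q(x)<1\}\times\bR^3$. This set is star-shaped about the origin. By Lemma \ref{collar}, $M_-$ is contractible.

\smallskip
\noindent
{\it Step} 3: {\it The piece $M_+$.}
On $M_+$ we have $x_1^2+x_2^2\geqslant1$, so there is a continuous map
$$
\rho:=(x_1,x_2):M_+\longrightarrow\bR^2\setminus\{0\}.
$$
As in Step 2, $M_+\setminus M_0=\{x_1^2+x_2^2>1+x_3^2\}\times\bR^3$. Shrinking $x_3$ and $t$ to zero deformation retracts this set onto $\{x_1^2+x_2^2>1\}$. So $\rho$ is a homotopy equivalence on $M_+\setminus M_0$, and hence on $M_+$ by Lemma \ref{collar}.

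\smallskip
By \eqref{wind}, the restriction of $\rho$ to $\Gamma$ has degree $m$. The diagram $M_-\leftarrow M_0\rightarrow M_+$ is therefore homotopy equivalent to $\{\mathrm{pt}\}\leftarrow S^1\rightarrow S^1$, in which the second map has degree $m$. The double mapping cylinder of this diagram is $P(m,1)$, and Lemma \ref{collar} gives (ii).
\end{proof}

Theorem D follows by specialization.

\begin{thm}\label{fields}
Let $k$ be a formally real field and $n\geqslant6$. For odd $m\geqslant 1$ put $B_m:=(A_m\otimes_{\bQ}k)^{[n-6]}$. Then
\begin{enumerate}
\item[\rm(i)] $B_m\otimes_kk(i)=k(i)^{[n]}$;
\item[\rm(ii)] if $B_m^{[a]}\cong B_{m'}^{[a]}$ as $k$-algebras for some $a\geqslant0$, then $m=m'$;
\item[\rm(iii)] if $m>1$, then $B_m$ is not a retract of a polynomial ring over $k$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Theorem \ref{main}(i).

The algebras $A_m$ and $A_{m'}$ are finitely presented over $\bQ$. So an isomorphism as in (ii) is defined, together with its inverse, over a finitely generated $\bQ$-subalgebra $\Lambda$ of $k$. By Theorem \ref{al} there is a homomorphism $\Lambda\to\bR$. Base change along it gives a homeomorphism
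$$
M(A_m)\times\bR^{n-6+a}\cong M(A_{m'})\times\bR^{n-6+a}.
$$
By Theorem \ref{main}(ii), the two fundamental groups are $\bZ/m\bZ$ and $\bZ/m'\bZ$. Hence $m=m'$.

If $B_m$ is a retract of $k^{[N]}$, the same specialization makes $M(A_m)\times\bR^{n-6}$ a retract of $\bR^N$. It is then simply connected, so $m=1$.
\end{proof}

\begin{rem}
Let $R$ be a $\bQ$-algebra with a homomorphism to a formally real field $k$, and let $m>1$. The $R$-algebra $A_m\otimes_{\bQ}R$ becomes a polynomial ring after adjoining $i$. It is not a polynomial ring over $R$, since its base change to $k$ is not one. This applies to $R=\bR[s]$ and to its localization at $(s)$. Thus Theorem B does not extend to six or more variables.
\end{rem}

For Theorem E we apply Lemma \ref{step} once more, with real forms as centres. The centres are straightened by the usual graph construction. We write $\Sigma$ for suspension.

\begin{prop}\label{susp}
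Let $C_1,\ldots,C_l$ be real forms of affine spaces with connected real loci. Then there is a real form $A$ of an affine space such that $M(A)$ is homotopy equivalent to $\Sigma M(C_1)\vee\cdots\vee\Sigma M(C_l)$.
\end{prop}

\begin{proof}
Adjoining variables does not change the homotopy type of a real locus. So we may assume that all the $C_j$ are forms of the same $\A^n$. Write $C_j=\bR[y_1,\ldots,y_N]/J_j$ with a common $N$. Put
$$
S:=\bR[s,y_1,\ldots,y_N,z_1,\ldots,z_n],\qquad u:=\prod_{j=1}^l(s-j),
$$
$$
I:=\bigcap_{j=1}^l\,(s-j,\ J_j,\ z_1,\ldots,z_n),\qquad A:=S[I/u].
$$

Since $C_j\otimes_{\bR}\bC=\bC^{[n]}$, there are polynomial maps $c_j:\bC^n\to\bC^N$ and $p_j:\bC^N\to\bC^n$ such that $p_j\circ c_j$ is the identity and the image of $c_j$ is the zero set of $J_j$. By interpolation, choose polynomial maps $c(s,\cdot)$ and $p(s,\cdot)$ which equal $c_j$ and $p_j$ at $s=j$. Set
$$
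z':=z+p(s,y),\qquad y':=y-c(s,z').
$$
Then $S\otimes_{\bR}\bC=\bC[s,z',y']$.

At a point with $s=j$ and $y'=0$ we have $y=c_j(z')$. Hence $p_j(y)=z'$ and $z=0$. Conversely, if $s=j$, $z=0$ and $y$ is a zero of $J_j$, then $y'=y-c_j(p_j(y))=0$. So the radical ideals $I\otimes_{\bR}\bC$ and $(u,y_1',\ldots,y_N')$ have the same zero set, and are equal. By Lemma \ref{step}, $A\otimes_{\bR}\bC$ is a polynomial ring in which $s$ is a variable. In particular, Lemma \ref{collar} applies to $M(A)$ and $u$.

Near $s=j$, the ring $A$ is the extended Rees algebra of the ideal $(J_j,z_1,\ldots,z_n)$ of $\bR[y,z]$, with parameter $s-j$. So $A/(s-j)A$ is the associated graded ring of this ideal. As $C_j$ is smooth, this is the symmetric algebra of the conormal module. Hence the subset $\{s=j\}$ of $M(A)$ is a vector bundle over $M(C_j)$.

The subset $\{u\neq0\}$ of $M(A)$ is $(\bR\setminus\{1,\ldots,l\})\times\bR^{N+n}$, which has $l+1$ contractible components. By Lemma \ref{collar}, $M(A)$ is homotopy equivalent to the chain $\Sigma M(C_1),\ldots,\Sigma M(C_l)$ in which consecutive members share a cone point. This chain is homotopy equivalent to the wedge.
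\end{proof}

We conclude with Theorem E.

\begin{thm}\label{homology}
For abelian groups $G_2,\ldots,G_r$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] There is a real form $A$ of some affine space such that $M(A)$ is simply connected, $H_d(M(A),\bZ)\cong G_d$ for $2\leqslant d\leqslant r$, and $H_d(M(A),\bZ)=0$ for $d>r$.
\item[\rm(ii)] Every $G_d$ is finite of odd order.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (i). The space $M(A)$ is the fixed point set of complex conjugation on the complex points of $A$, which form a copy of $\bC^n$. By Theorem \ref{smith} and the universal coefficient theorem, $G_d/2G_d=0$ for every $d$. A real algebraic set has finitely generated homology groups, so (ii) follows.

Assume (ii). By Theorem \ref{main} and repeated use of Proposition \ref{susp} with $l=1$, every $P(m,d)$ with $m$ odd and $d\geqslant1$ is homotopy equivalent to the real locus of a real form of an affine space. Write $G_d=\bigoplus_j\bZ/m_{d,j}\bZ$ with odd $m_{d,j}\geqslant 1$. Apply Proposition \ref{susp} to forms whose real loci have the homotopy types $P(m_{d,j},d-1)$. The resulting form has real locus homotopy equivalent to $\bigvee_{d,j}P(m_{d,j},d)$. This space is simply connected and has the required homology.
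\end{proof}

\end{document}
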